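\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\prf}{\noindent\underline{Proof:}\ }
\newcommand{\finprf}{\null\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\la}{\lambda}

\title{Global attraction for the sine-Gordon equation\\ with $\delta$-type impurity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the late-time behaviour, on bounded sets, of all finite-energy solutions of the sine-Gordon equation coupled to a point impurity which breaks integrability. No smallness, symmetry or Fermi golden rule is assumed. The field at the impurity always converges. Around it, the solution either tends to a static one or approaches reflectionless solutions, such as wobbling kinks, on which the impurity exerts no force. In particular, impurity modes of any amplitude and frequency are radiated away. We treat each half-line as an integrable system with its own spectral data. The late-time fields are then meromorphic in time, and the matching conditions at the impurity control their poles.
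\end{abstract}

\section{Introduction}

A point defect in a nonlinear medium can store energy in localized oscillations. The standard example is the sine-Gordon field with a $\delta$-function impurity, which models a microshort in a Josephson junction \cite{MS} and produces resonant kink scattering \cite{KFV,GHW}. The half-line model with a Robin condition shows similar effects \cite{ADP}. One expects the trapped oscillations to leak away. This is an instance of Komech's global attractor conjecture \cite{KKo}: for a generic Hamiltonian wave equation without continuous symmetries, every finite-energy solution should converge on bounded sets to a static one.

The rigorous results closest to this question are of three kinds. If the field equation is linear and only the impurity is nonlinear, global attraction is known for large data \cite{KK,KKo}. If the bulk is nonlinear, trapped modes are known to decay for small data under a Fermi golden rule \cite{SW,BC}, and the existence of breathers has been studied when they are small \cite{KMM,GGSZ} or close to those of sine-Gordon \cite{Den,BMW}. Finally, large data can be handled in integrable cases, such as sine-Gordon without impurity \cite{CLL}. For the nonlinear Schr\"odinger (NLS) equation with a $\delta$ impurity, compare the integrable even sector \cite{DP} and the finite-time description of fast solitons \cite{HMZ}. As far as we know, the problem was open for large solutions of sine-Gordon with a non-integrable impurity, and so was the existence of large impurity breathers. We settle both questions here.

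We split the line as in the treatment of a $\delta$ impurity in the NLS model by Caudrelier, Mintchev and Ragoucy \cite{CMR}. They regard the half-lines as two copies of the integrable system, generate the field on each from its own spectral function through the Rosales expansion, and let the impurity relate the two functions. We study the limits of a solution as $t\to\infty$. On each half-line, such a limit turns out to be generated by a matrix function which is holomorphic away from the unit circle, $0$ and $\infty$. Its boundary values are therefore meromorphic in time, and the matching conditions can be tested at their complex poles.

Other ingredients also have known origins. The division into a spectral restriction on the limits and a rigidity argument is that of \cite{KK}. The time part of the Lax pair is used along the boundary as in \cite{Skl,Fok}. That limits are reflectionless is in the spirit of Remling's theorem \cite{Rem}, and the continuation in time is the loop group argument of \cite{SeW}. Complex singularities were used against breathers in \cite{Den,BMW}.

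The model and the result are presented in section \ref{s2}. Section \ref{s3} constructs the spectral data of the limits, and section \ref{s4} matches them at the impurity. Section \ref{s5} discusses the scope of the result. Two technical proofs are placed in appendices \ref{appA} and \ref{appB}.

\section{Adding an impurity to the sine-Gordon model\label{s2}}

\subsection{The model}

We consider a real field obeying
\begin{equation}\label{sg}
u_{tt}-u_{xx}+\sin u+\delta(x)f(u)=0 ,
\end{equation}
with conserved energy
\begin{equation}
\mathcal E=\int_\RR\Big(\tfrac12u_t^2+\tfrac12u_x^2+1-\cos u\Big)dx+F(u(t,0)),\qquad F(u)=\int_0^uf .
\end{equation}
The equation with $f=0$ will be called \emph{free}.

\begin{defi}\label{adm}
The force $f$ is admissible if it is entire and real on $\RR$, if $F$ is bounded below on $\RR$, and if $f$ is not of the form
\begin{equation}\label{exc}
\sum_{|j|\le n}c_j\,e^{iju/2n},\qquad n\ge1 .
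\end{equation}
\end{defi}
The linear impurity $f=2\eta u$, $\eta>0$, and the microshort $f=\epsilon\sin u$, $\epsilon\ne0$, are admissible. The family (\ref{exc}) contains $f=0$ and the forces $\beta\sin\frac{u-u_0}2$, for which the even sector is integrable \cite{Skl,GZ}. We assume throughout that $f$ is admissible.

\begin{defi}
Put $u_\alpha(t,x)=u(t,\alpha x)$ for $\alpha=\pm$ and $x\ge0$. Equation (\ref{sg}) means that $u_\pm$ solve the free equation for $x>0$, and that
\begin{equation}\label{match}
u_+(t,0)=u_-(t,0)=:g(t),\qquad h_+(t)+h_-(t)=f(g(t)),
\end{equation}
where $h_\alpha=\partial_xu_\alpha(t,0)$. Finite energy means $u_t,u_x,\sin\frac u2\in L^2(\RR)$.
\end{defi}

The Cauchy problem is solved along characteristics. The incoming derivatives $p_\alpha=(\partial_t+\partial_x)u_\alpha$ satisfy
\begin{gather}
p_\alpha(t+s,x)=p_\alpha(t,x+s)-\int_0^s\sin u_\alpha(t+\sigma,x+s-\sigma)\,d\sigma ,\label{char}\\
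2g'=p_+(t,0)+p_-(t,0)-f(g),\qquad h_\alpha=p_\alpha(t,0)-g' ,\label{char2}
\end{gather}
and the outgoing ones are transported in the same way. Picard iteration and conservation of energy give a unique solution for all $t\in\RR$. It depends continuously on the data in the energy norm, and so do the traces $g',h_\alpha\in L^2_{loc}$. Piecewise smooth data, compatible at the origin and constant near $\pm\infty$, are dense and give $C^2$ fields $u_\pm$.

The limits $u(t,\pm\infty)\in2\pi\ZZ$ do not depend on $t$, and the energy controls $\int|u_x\sin\frac u2|\,dx$. Together with (\ref{char})--(\ref{char2}), this gives
\begin{equation}\label{bounds}
\|u\|_\infty+\|u_t\|_2+\|u_x\|_2+\|\sin\tfrac u2\|_2+\|g'\|_{L^2(t,t+1)}+\|h_\alpha\|_{L^2(t,t+1)}\le C
\end{equation}
for all $t$. Hence every sequence $t_n\to\infty$ has a subsequence along which
\begin{equation}\label{limit}
u(t_n+t,x)\longrightarrow w(t,x)
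\end{equation}
locally uniformly on $\RR^2$. The first derivatives converge weakly at each time, and the traces $h_\alpha$ converge weakly in $L^2_{loc}$. The characteristic equations pass to the limit, so $w$ is a finite-energy solution of (\ref{sg}) and its traces are the limiting ones. We call $w$ a \emph{limit field} of $u$.

We shall also use \emph{sideways uniqueness}: the pair $(g,h_\alpha)$, given for all $t\in\RR$, determines the field on the half-line $\alpha$. This follows from d'Alembert's formula with $x$ as evolution variable and Gronwall's lemma.

\subsection{Late-time behaviour}

\begin{theo}\label{main}
For every finite-energy solution of (\ref{sg}), the limit $g_\infty=\lim_{t\to\infty}u(t,0)$ exists.
\begin{itemize}
\item[(i)] If $f(g_\infty)\ne0$ or $g_\infty\in2\pi\ZZ$, there is a static finite-energy solution $S$ such that $u(t,\cdot)\to S$ locally uniformly and $u_t(t,\cdot)\to0$ weakly in $L^2$. If $g_\infty\in2\pi\ZZ$, then $S\equiv g_\infty$.
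\item[(ii)] Otherwise, every limit field satisfies $w(t,0)\equiv g_\infty$ and solves the free equation on the whole line. It is reflectionless, and its eigenvalues lie on the unit circle.
\end{itemize}
Case (ii) does not occur if $u$ is even in $x$.
\end{theo}
The last property in (ii) means that the left and right Jost solutions of $w$ (section \ref{s31}) are orthogonal for almost every real $\la$, and independent for $\im\la>0$, $|\la|\neq1$. Eigenvalues on the unit circle are those of kinks and breathers at rest.

\begin{coro}\label{cor}
\begin{itemize}
\item[(a)] For $f=2\eta u$, $\eta>0$, every finite-energy solution converges to a static one. The same holds on the half-line with the boundary condition $u_x=\frac12f(u)$, for every admissible $f$.
\item[(b)] For $f=\epsilon\sin u$, $0<|\epsilon|\le2$, either $u$ converges locally to a constant in $2\pi\ZZ$, or $g_\infty\in\pi+2\pi\ZZ$ and $w-g_\infty$ is odd for every limit field. The first alternative holds whenever $\mathcal E<8+2\epsilon$.
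\item[(c)] A time-periodic finite-energy solution is either static, or a free solution whose value at $x=0$ is a fixed zero of $f$.
\end{itemize}
\end{coro}
\prf In (a), the only zero of $2\eta u$ lies in $2\pi\ZZ$, and the half-line problem is the even sector. In (b), a static solution with $f(g)\ne0$ needs $|f(g)|=4|\sin\frac g2|$ (section \ref{s44}), which is impossible for $|\epsilon|\le2$. Oddness follows from sideways uniqueness. If $g_\infty\in\pi+2\pi\ZZ$, each half-line carries in the limit at least the energy $\int_0^\pi2\sin\frac v2\,dv=4$, and $F(g_\infty)=2\epsilon$. For (c), a periodic solution is one of its own limit fields.\finprf

\noindent\textbf{Remark:} Case (ii) cannot be removed. The wobbling kinks \cite{Seg} equal $\pi$ at $x=0$ for all times, so they solve (\ref{sg}) with $f=\epsilon\sin u$. On the other hand, for $-2<\epsilon<0$ the vacuum has an impurity mode of frequency $\sqrt{1-\epsilon^2/4}$. By (b) it always decays, however high the first harmonic that reaches the continuum.

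\section{Spectral data on the half-lines\label{s3}}

In this section we fix one half-line and drop the index $\alpha$.

\subsection{Lax pair and Jost solution\label{s31}}

Let $\sigma_j$ be the Pauli matrices and $G=e^{iu\sigma_1/4}$. We use the Lax pair \cite{FT}
\begin{gather}
U=\frac1{4i}\big(u_t\sigma_1+\la N_+-\la^{-1}N_-\big),\qquad
V=\frac1{4i}\big(u_x\sigma_1+\la N_++\la^{-1}N_-\big),\\
N_\pm=G^{\pm1}\sigma_3G^{\mp1}=\sigma_3\cos\tfrac u2\pm\sigma_2\sin\tfrac u2 ,\nonumber
\end{gather}
for which $U_t-V_x+[U,V]=\frac1{4i}(u_{tt}-u_{xx}+\sin u)\sigma_1$. Adding $2\pi$ to $u$ conjugates $U$ and $V$ by $\sigma_1$. We write
\begin{equation}
\la=\xi+i\kappa,\qquad k=\frac{\la-\la^{-1}}4,\qquad\omega=\frac{\la+\la^{-1}}4,\qquad\varkappa=\min(\im k,1).
\end{equation}
Note that $\im k=\frac\kappa4(1+|\la|^{-2})$ and $\im\omega=\frac\kappa4(1-|\la|^{-2})$.

Let $T(t',t)=T(\la;t',t)$ be the propagator of $\Psi_t=V\Psi$ along $x=0$. It depends only on $(g,h)$, is holomorphic in $\la\ne0$, and satisfies
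\begin{equation}\label{sym}
\det T=1,\qquad T(\bar\la)^*=T(\la)^{-1}.
\end{equation}

The map $\la\mapsto-1/\la$ preserves the upper half-plane and $k$, and reverses $\omega$. Moreover, $\sigma_3U(-1/\la)\sigma_3$ and $-\sigma_3V(-1/\la)\sigma_3$ are the Lax matrices of the time-reversed field. Statements for $|\la|<1$ thus follow from those for $|\la|>1$, provided we also allow $t_n\to-\infty$ in (\ref{limit}). We refer to this as the \emph{inversion symmetry}.

\begin{lem}\label{jost}
For $\kappa>0$, the equation $\Psi_x=U\Psi$ has a Jost solution $e^{i(kx+\omega t)}\psi$, where $\psi$ tends to a fixed unit vector as $x\to\infty$. The value $\psi(t)=\psi(\la,t)$ at $x=0$ is holomorphic in $\la$, and
\begin{equation}\label{evol}
0<|\psi(t)|\le1,\qquad T(t',t)\psi(t)=e^{i\omega(t'-t)}\psi(t').
\end{equation}
There is a scalar function $a(\la,t)$, holomorphic for $\kappa>0$, with $|a|\le|\psi|$ and $|a(iY,t)-1|\le C/Y$ for $Y\ge1$, uniformly in $t$.
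\end{lem}
\prf We may assume $u(t,\infty)=0$. For $G^{-1}\psi=(b,a)^T$, the equation with limit $(0,1)^T$ reads
\begin{gather*}
b(x)=-\int_x^\infty e^{2ik(x'-x)}(W_{11}b+W_{12}a)\,dx',\qquad
a(x)=1-\int_x^\infty(W_{21}b+W_{22}a)\,dx',\\
4iW=(u_t+u_x)\sigma_1+\la^{-1}\big((1-\cos u)\sigma_3+\sin u\,\sigma_2\big).
\end{gather*}
Here $W\in L^2$ and its diagonal is in $L^1$. On a half-line $[x_0,\infty)$ with $x_0$ large, this system is a contraction for $a\in L^\infty$, $b\in L^2\cap L^\infty$, locally uniformly in $\la$. This gives a nonzero solution, holomorphic in $\la$ and continuous in the data. Next,
\[
\partial_x|\psi|^2=\frac\kappa2\langle(1+N_+)\psi,\psi\rangle+\frac\kappa{2|\la|^2}\langle(1+N_-)\psi,\psi\rangle\ge0 ,
\]
so $|\psi|\le1$. For $\la=iY$, Young's inequality gives $\|b\|_2\le C/Y$, and then $|a-1|\le\|W_{21}\|_2\|b\|_2+\|W_{22}\|_1\le C/Y$.

If the field is $C^2$ and vanishes for large $x$, the Jost solution also solves $\Psi_t=V\Psi$, because it does so for large $x$ and the curvature is zero. This proves the identity in (\ref{evol}) for a dense set of solutions, and by continuity for all.\finprf

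A free solution on the whole line has in the same way a left Jost solution, equal to $e^{-i(kx+\omega t)}$ times a vector of norm at most one.

\subsection{Absence of radiation in the limit}

The next estimate says that, away from the unit circle, $T$ grows no faster than it does in the vacuum. It holds uniformly in time, and its constant tends to one on the real axis. The proof is given in appendix \ref{appA}.

\begin{prop}\label{growth}
For each $\delta>0$ there is $K$ such that, for $\kappa>0$, $\big|\log|\la|\big|\ge\delta$ and all $t,t'\in\RR$,
\begin{equation}\label{Tb}
\|T(t',t)\|\le\exp\big(|\im\omega|\,|t'-t|+K\varkappa\big).
\end{equation}
\end{prop}

We now fix a limit field $w$. \emph{Until the end of section \ref{s43}, the symbols $g$, $h$, $G$ and $T$ refer to $w$ at $x=0$.} Solutions of linear differential equations converge when the coefficients converge weakly in $L^2_{loc}$. So the propagators of $u(t_n+\cdot)$ converge to $T$, which therefore obeys (\ref{Tb}).

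\begin{lem}\label{two}
There is a vector $\phi(t)=\phi(\la,t)$, holomorphic for $\kappa>0$ and not identically zero, such that $|\phi|\le1$ and
\begin{equation}\label{phi}
T(t',t)\phi(t)=e^{i\omega(t'-t)}\phi(t') .
\end{equation}
For $\big|\log|\la|\big|\ge\delta$ it satisfies
\begin{equation}\label{comp}
|\phi(t)|\le e^{K\varkappa}|\phi(t')|\qquad\text{for all }t,t'\in\RR .
\end{equation}
\end{lem}
\prf By Montel's theorem and (\ref{evol}), $\psi(t_n+t)$ converges for all $t$ along a subsequence. The limit $\phi(t)$ satisfies (\ref{phi}), and it is nonzero at $\la=iY$ for large $Y$.

Let $|\la|>1$. By (\ref{evol}) and (\ref{Tb}), $|\psi(s)|\le e^{K\varkappa}|\psi(s')|$ whenever $s<s'$. If $t_n\to+\infty$, take $s=t_n+t$ and $s'=t_m+t'$, and let first $m$ and then $n$ tend to infinity. If $t_n\to-\infty$, reverse the order of the limits. The case $|\la|<1$ follows by inversion symmetry.\finprf

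Inequality (\ref{comp}) holds in both directions of time. This is the form in which we use the fact that a limit field neither emits nor absorbs anything.

\subsection{Generating the limit field}

\begin{prop}\label{fact}
There are matrices $H(\la)$ and $Z(\la,t)$, holomorphic for $|\la|\ne0,1$, such that
\begin{equation}\label{TZ}
T(\la;t,0)=Z(\la,t)\,e^{tH(\la)},\qquad t\in\RR .
\end{equation}
The matrix $Z$ is also holomorphic at $\la=\infty$ and $\la=0$, with
\begin{equation}\label{Zinf}
Z(\infty,t)=Z(0,t)^{-1}=e^{i(g(t)-g(0))\sigma_1/4}.
\end{equation}
\end{prop}
\prf By inversion symmetry we only treat $|\la|>1$. The conjugation by $\sigma_3$ in that symmetry accounts for the inverse in (\ref{Zinf}).

\emph{A second solution.} Let $\kappa>0$, with $\la$ outside the discrete set where $\phi$ vanishes. For $s>0$ choose $v_s$ with $\det(v_s,\phi(-s))=1$ and $|v_s|=1/|\phi(-s)|$. By (\ref{Tb}) and (\ref{comp}), the vector $e^{i\omega(t+s)}T(t,-s)v_s$ has norm at most $e^{2K\varkappa}/|\phi(t)|$ for $t\ge-s$. A subsequential limit as $s\to\infty$ is a bounded vector $\chi(t)$ with
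\begin{equation}\label{chi}
T(t',t)\chi(t)=e^{-i\omega(t'-t)}\chi(t'),\qquad\det(\chi,\phi)=1,\qquad|\chi||\phi|\le e^{2K\varkappa}.
\end{equation}
The determinant of two solutions of the first relation is proportional to $e^{2i\omega t}$, which is unbounded on $\RR$. Hence every bounded solution of that relation is a multiple of $\chi$. Likewise, every bounded solution of (\ref{phi}) is a multiple of $\phi$.

The vector $\chi$ is holomorphic in $\la$. Indeed, near a point $\la_0$ we can repeat the construction with $v_s(\la_0)/\det\big(v_s(\la_0),\phi(\la,-s)\big)$ in place of $v_s$. By Cauchy's estimate, the denominator stays close to $1$ on a neighbourhood independent of $s$. Montel's theorem and uniqueness then apply.

\emph{Reflection across the real axis.} Let $P(\la)v=\det(\chi(0),v)\,\phi(0)$. This is the projection onto $\phi(0)$ along $\chi(0)$, and
\begin{equation}\label{Pb}
\|P\|=|\chi(0)||\phi(0)|\le e^{2K\varkappa}.
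\end{equation}
So the zeros of $\phi$ are removable singularities of $P$. A rank one projection in $\CC^2$ satisfies $\|P-P^*\|^2=\|P\|^2-1$, which here tends to zero as $\kappa\to0$. The reflection principle, applied to the functions $\langle Pv,v\rangle$, extends $P$ holomorphically to $|\la|>1$, with $P(\bar\la)=P(\la)^*$. Since $P$ is bounded for $|\la|\ge2$, it is holomorphic at $\infty$.

\emph{Factorization.} Put $H=i\omega(2P-1)$ and $Z=T(t,0)e^{-tH}$. For $\kappa>0$,
\[
Zv=\det(\chi(0),v)\,\phi(t)+\det(v,\phi(0))\,\chi(t),
\]
so $\|Z\|\le2e^{3K\varkappa}$. Both $T$ and $e^{-tH}$ have the properties (\ref{sym}), hence so has $Z$. Thus $Z$ is bounded on all of $|\la|\ge2$, and is holomorphic at $\infty$.

Finally, let $\la\to+\infty$ along the real axis. The matrix $G(t)^{-1}T(t,0)G(0)$ is the propagator of $-i\omega\sigma_3+\frac1{4i}(g'+h)\sigma_1+O(1/\la)$. By the Riemann--Lebesgue lemma it equals $e^{-i\omega t\sigma_3}+o(1)$. Therefore
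\[
Z(\la,t)=G(t)\,e^{-i\omega t\sigma_3}\,G(0)^{-1}e^{i\omega t(1-2P(\infty))}+o(1).
\]
The main term is periodic in $\omega$ and has a limit. It is thus constant, equal to its value $G(t)G(0)^{-1}$ at $\omega=0$.\finprf

The matrices $H_\pm$ obtained on the two half-lines play the role of the two spectral functions of \cite{CMR}. We next recover the boundary values from them.

\section{Matching at the impurity\label{s4}}

\subsection{Complex times}

Put $y=e^{ig/2}$ and, on either half-line,
\[
\widetilde T(\la,t)=Z(\infty,t)^{-1}T(\la;t,0),\qquad\widetilde Z(\la,t)=Z(\infty,t)^{-1}Z(\la,t).
\]
\begin{prop}\label{mero}
The function $y$, and the entries of $\widetilde T(\la,\cdot)$ for $\frac12<|\la|<2$, extend to meromorphic functions of finite order of $t\in\CC$.
\end{prop}
\prf Let $\Gamma$ be the oriented boundary of the annulus $\frac12<|\la|<2$. For $\la$ outside the closed annulus, Cauchy's formula gives
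\begin{equation}\label{cauchy}
\frac1{2\pi i}\int_\Gamma\frac{\widetilde Z(\mu,t)}{\mu-\la}\,d\mu=1-\widetilde Z(\la,t),\qquad
\int_\Gamma\frac{\widetilde Z(\mu,t)e^{tH(\mu)}}{\mu-\la}\,d\mu=0 ,
\end{equation}
because $\widetilde Ze^{tH}=\widetilde T$ is holomorphic in the annulus. Combining these and letting $\la$ tend to $\Gamma$, we get
\begin{equation}\label{fred}
\widetilde Z(\la,t)+\frac1{2\pi i}\int_\Gamma\widetilde Z(\mu,t)\,\frac{1-e^{tH(\mu)}e^{-tH(\la)}}{\mu-\la}\,d\mu=1,\qquad\la\in\Gamma .
\end{equation}
Write this as $(1+\mathsf K_t)\widetilde Z=1$ in $L^2(\Gamma)$. The kernel is entire in $t$ and vanishes at $t=0$. It is holomorphic on a fixed neighbourhood of $\Gamma\times\Gamma$, where it is bounded by $e^{C(1+|t|)}$. Truncating its Laurent series in $\la$ on each circle shows that the singular values of $\mathsf K_t$ obey $s_j\le e^{C(1+|t|)-cj}$, with $c>0$.

For a trace class operator $\mathsf K$, both $\det(1+\mathsf K)$ and $\det(1+\mathsf K)(1+\mathsf K)^{-1}$ are holomorphic in $\mathsf K$ and bounded by $\prod_j(1+s_j)$ \cite{GK}. Here the product is at most $e^{C(1+|t|)^2}$, and the determinant equals $1$ at $t=0$. So $\widetilde Z|_\Gamma$ agrees, for real $t$ outside a discrete set, with a quotient of entire functions of order at most two. By Cauchy's formula the same holds for $\widetilde T(\la,t)$ and for $\widetilde Z(0,t)$. The latter equals $e^{-i(g(t)-g(0))\sigma_1/2}$ by (\ref{Zinf}).\finprf

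Fix $\la$ in the annulus. Let $z_1,z_2$ be the components of a solution $T(t,0)v$ on the eigenvectors $(1,\pm1)^T$ of $\sigma_1$, chosen with $z_1(0)z_2(0)\ne0$. They obey
\begin{equation}\label{sys}
4iz_1'=hz_1+(\la y+\la^{-1}y^{-1})z_2,\qquad4iz_2'=-hz_2+(\la y^{-1}+\la^{-1}y)z_1 .
\end{equation}
By proposition \ref{mero}, they are meromorphic up to the factors $y^{\pm1/2}$. So $z_2/z_1$ is meromorphic, and $z_j'/z_j$ is meromorphic with at most simple poles. Then (\ref{sys}) shows that $h$ is meromorphic too, and that
\begin{equation}\label{key}
\Big(4i\frac{z_1'}{z_1}-h\Big)\Big(4i\frac{z_2'}{z_2}+h\Big)=\la^2+\la^{-2}+y^2+y^{-2}.
\end{equation}

\subsection{The field at the impurity}

\begin{prop}\label{gconst}
For every limit field, $g$ is constant.
\end{prop}
\prf Suppose that $y$ has a zero or a pole of order $n\ge1$ at $t_0$. The right-hand side of (\ref{key}) then has a pole of order $2n$. If $h$ has a pole of order $m\ge2$ at $t_0$, the left-hand side has one of order $2m$, so $m=n$. In all cases, $h_+$ and $h_-$ have poles of order at most $n$.

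The function $g=-2i\log y$ continues analytically along every path avoiding the zeros and poles of $y$. Since $f$ is entire, the matching condition $f(g)=h_++h_-$ persists along the path. A turn around $t_0$ changes $g$ by $\pm4\pi n$ and leaves $h_\pm$ unchanged. Hence $f$ has period $4\pi n$.

Near $t_0$ we have $y=s^{\pm n}$ in a local coordinate $s$. The values taken there by the branches of $g$ fill an upper or a lower half-plane, and
\[
|f(g)|\le C|s|^{-n}=Ce^{|\im g|/2}.
\]
As $f$ is real and periodic, this bound holds on all of $\CC$. The Fourier series of $f$ then reduces to (\ref{exc}), contrary to definition \ref{adm}.

So $y$ is entire, has no zeros, and has finite order. By Hadamard's theorem $g$ is a polynomial. It is bounded on $\RR$, hence constant.\finprf

\subsection{The slopes at the impurity\label{s43}}

We need a special case of the trivial monodromy conditions of \cite{DG}. A proof is included in appendix \ref{appB}.

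\begin{lem}\label{mono}
Let $q(s)=c_{-2}s^{-2}+c_{-1}s^{-1}+c_0+\cdots$ be meromorphic at $s=0$. If, for infinitely many $\zeta$, all solutions of $z''=(q-\zeta)z$ are meromorphic at $0$, then $c_{-1}=0$.
\end{lem}

\begin{prop}\label{hconst}
Let $g_0$ be the constant value of $g$.
\begin{itemize}
\item[(i)] If $f(g_0)\ne0$, then $h_+$ and $h_-$ are constant.
\item[(ii)] If $g_0\in2\pi\ZZ$, then $h_+=h_-=0$.
\end{itemize}
\end{prop}
\prf (i) Since $y$ is constant, all solutions of (\ref{sys}) are meromorphic of finite order, and by (\ref{key}) the poles of $h$ are simple. Put $\beta=h/4i$. For all but finitely many $\la$ in the annulus, (\ref{sys}) is equivalent to
\[
z_1''=(\beta'+\beta^2-\zeta)z_1,\qquad16\,\zeta=\la^2+\la^{-2}+y^2+y^{-2}.
\]
Suppose $\beta=\nu/s+\beta_0+O(s)$ at a pole, where $s=t-t_0$ and $\nu\ne0$. The residue of $\beta'+\beta^2$ is $2\nu\beta_0$, so lemma \ref{mono} gives $\beta_0=0$. Thus the Laurent series of $h_\pm$ at a pole has no constant term. But $h_++h_-=f(g_0)$. A pole of one function is then a pole of the other, and adding the constant terms gives $f(g_0)=0$. This is excluded, so $h_\pm$ are entire.

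By (\ref{key}), $|h|\le C(1+|z_1'/z_1|+|z_2'/z_2|)$. For a meromorphic $z$ of finite order, the mean of $\log^+|z'/z|$ over the circle $|t|=r$ is $O(\log r)$ \cite{Hay}. Hence $h$ is a polynomial, and by (\ref{bounds}) it is constant.

(ii) After conjugating by $\sigma_1$ if necessary, $V=\frac h{4i}\sigma_1-i\omega\sigma_3$. The vector of lemma \ref{two} then satisfies
\begin{equation}\label{monot}
\partial_t|\phi|^2=4\im\omega\,|\phi_1|^2 .
\end{equation}
For $|\la|\ne1$, the component $\phi_1$ is square integrable and uniformly continuous in $t$, so it tends to zero as $t\to\pm\infty$. By Montel's theorem, $\phi\to(0,A_\pm)^T$ along some sequences $t\to\pm\infty$. The functions $A_\pm(\la)$ are bounded and holomorphic, and by (\ref{comp}) they are not identically zero.

Let $\ell=\log|A_+/A_-|$. It vanishes on the unit semicircle by (\ref{monot}), and $|\ell|\le K\varkappa$ for $\big|\log|\la|\big|\ge\delta$ by (\ref{comp}). So $A_+$ and $A_-$ have the same zeros, and $\ell$ is a difference of two nonnegative harmonic functions. Its boundary measure is carried by $\{1,-1\}$, that is
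\[
\ell=\frac{c_+\kappa}{|\la-1|^2}+\frac{c_-\kappa}{|\la+1|^2}.
\]
Since $\ell=0$ on the semicircle, $c_\pm=0$. Now (\ref{monot}) gives $\phi_1\equiv0$, and the equation for $\phi_1$ gives $h=0$.\finprf

\subsection{Proof of theorem \ref{main}\label{s44}}

The accumulation points of $u(t,0)$ as $t\to\infty$ form a compact interval. By proposition \ref{gconst}, each of them is the constant value $g_0$ of some limit field $w$ at $x=0$.

Suppose $f(g_0)\ne0$. Then $h_\pm$ are constant, and $w$ is static by sideways uniqueness. A static field of finite energy satisfies $w_x^2=4\sin^2\frac w2$ on each half-line. So $|h_+|=|h_-|$, and since their sum is not zero,
\begin{equation}\label{stat}
h_+=h_-=\tfrac12f(g_0),\qquad f(g_0)^2=16\sin^2\tfrac{g_0}2 .
\end{equation}
Thus every accumulation point is a zero of $f(v)\big(f(v)^2-16\sin^2\frac v2\big)$. This entire function is not identically zero, since $0$ and $\pm4\sin\frac v2$ belong to (\ref{exc}). The interval is therefore a single point $g_\infty$.

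If $f(g_\infty)\ne0$, then (\ref{stat}) and sideways uniqueness show that all limit fields equal the same static solution. If $g_\infty\in2\pi\ZZ$, they all equal $g_\infty$, by proposition \ref{hconst}(ii). This proves (i).

In the remaining case $h_++h_-=0$, so each limit field $w$ is a free solution on the line. Its right and left Jost solutions give, at $x=0$, bounded solutions $\psi_w$ of (\ref{phi}) and $\chi_w$ of the first relation in (\ref{chi}). For $|\la|>1$ they are multiples of $\phi$ and $\chi$ wherever $\phi\neq0$. By (\ref{chi}) and continuity,
\[
0<|\chi_w||\psi_w|\le e^{2K\varkappa}\,|\det(\chi_w,\psi_w)| .
\]
The same holds for $|\la|<1$ by inversion symmetry. So the two vectors are independent off the unit circle, and their boundary values on $\RR$ are orthogonal. This proves (ii).

Finally, if $u$ is even and $f(g_\infty)=0$, then $h_+=h_-=0$ for every limit field. Such a field is static, and $w_x^2=4\sin^2\frac w2$ forces $g_\infty\in2\pi\ZZ$.\finprf

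\section{Discussion and conclusions\label{s5}}

We have shown that an admissible point impurity cannot sustain any oscillation of the sine-Gordon field at its own position. The two half-lines were described by separate spectral data, and the impurity entered the rigidity argument only through the matching conditions. No resonance condition had to be checked, because the poles in complex time account for all harmonics at once.

Some restriction on $f$ is necessary, as the ordinary breather shows for $f=0$. Equation (\ref{key}) explains the special role of the integrable forces $\beta\sin\frac{u-u_0}2$: they have poles of exactly the order that the slopes can match. The family (\ref{exc}) also contains forces such as $\sin\frac u4$, about which we make no claim.

The theorem is local and gives no rate. Derivatives are only shown to converge weakly, and the waves that leave to infinity are not described. Proposition \ref{mero} rests on the fact that the non-radiating spectrum lies on the unit circle, which is compact. For the NLS model the corresponding set is the imaginary axis, so that case needs a further idea.

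\section*{Appendix}
\appendix

\section{Proof of proposition \ref{growth}\label{appA}}

By inversion symmetry we take $|\la|>1$, so that $\varkappa$ is comparable to $\min(\kappa,1)$. Since $\|T^{-1}\|=\|T\|$, we may assume $t<t'$. Put $\gamma=\im\omega$ and
\[
\Phi(\la)=\log\|T(t',t)\|-\gamma(t'-t).
\]
This function is subharmonic for $\kappa>0$. It is continuous up to the real axis, where it vanishes because $T$ is unitary. The constants below depend only on $\delta$ and on (\ref{bounds}).

\emph{Triangular form.} The Hermitian part of $V$ has norm at most $\kappa/2$. Let $\Psi(s)=e^{i\omega s}\psi(s)$, and let $Q(s)\in SU(2)$ have first column $\Psi/|\Psi|$. The matrix $Q^*VQ-Q^*Q'$ is upper triangular, with diagonal $\pm(\log|\Psi|)'$. Since $Q^*Q'$ is anti-Hermitian, its off-diagonal entry has modulus at most $\kappa$. Solving the triangular system and using $|\psi|\le1$, we obtain
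\begin{equation}\label{tri}
e^{\Phi}\le\frac1{|\psi(t)|}+\frac1{|\psi(t')|}+\kappa\int_0^\infty\frac{e^{-2\gamma\sigma}}{|\psi(t'-\sigma)|^2}\,d\sigma .
\end{equation}
We also note that $\big|\partial_s\log|\psi(s)|\big|\le\kappa/2+\gamma\le\kappa$.

\emph{Size of $\psi$.} The function $L(\la,s)=-\log|a(\la,s)|$ is nonnegative and superharmonic in $\la$, and $1/|\psi|\le e^L$. For $Y>\kappa$,
\[
L(iY,s)\ge\frac1\pi\int_\RR\frac{(Y-\kappa)\,L(\xi+i\kappa,s)}{\xi^2+(Y-\kappa)^2}\,d\xi .
\]
Multiply by $Y$ and let $Y\to\infty$. Lemma \ref{jost} and Fatou's lemma give
\[
\int_\RR L(\xi+i\kappa,s)\,d\xi\le C\qquad\text{for all }\kappa>0,\ s\in\RR .
\]
Let $D$ be a disc of radius $\varrho$ whose fourfold enlargement lies in the upper half-plane. The mean of $L$ over $D$ is then at most $C/\varrho$. In the plane, the weak Harnack inequality \cite[Theorem 8.18]{GT} bounds the mean of $L^3$ over $D$ by $C(\inf_DL)^3$. So that mean is at most $C\varrho^{-3}$.

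\emph{Interior bound.} Let $\la_0=\xi_0+i\kappa_0$ with $\log|\la_0|\ge\delta/2$. Take $D$ centred at $\la_0$, with $\varrho=c_1\min(\kappa_0,1)$ and $c_1$ small. On $D$ we have $\kappa\le2\kappa_0$ and $\gamma\ge c\kappa_0$, with $c>0$. Put $L_j=L(\cdot,t'-j/\kappa_0)$. Cutting the integral in (\ref{tri}) into pieces of length $1/\kappa_0$ gives
\[
e^\Phi\le e^{L(\cdot,t)}+C\sum_{j\ge0}e^{2L_j-2cj}\le e^{L(\cdot,t)}+C\exp\sup_{j\ge0}\,(2L_j-cj).
\]
Since $X-cj\le X^3/(cj)^2$ for $X\ge0$ and $j\ge1$,
\[
\Phi\le C+L(\cdot,t)+2L_0+\sum_{j\ge1}\frac{8L_j^3}{c^2j^2}\qquad\text{on }D .
\]
Averaging over $D$ and using subharmonicity, we get
\begin{equation}\label{int}
\Phi(\la_0)\le C\min(\kappa_0,1)^{-3}.
\end{equation}

\emph{Approach to the real axis.} Fix a small $d=d(\delta)$, and let $\log|\la_0|\ge\delta$. If $\kappa_0\ge d/4$, then (\ref{int}) already proves the claim. Otherwise, consider the isosceles triangle in the upper half-plane with base $[\xi_0-d,\xi_0+d]$ and base angles $\pi/8$. It contains $\la_0$ and lies in $\log|\la|\ge\delta/2$. The function
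\[
B(\la)=\im\big[(\xi_0+d-\la)^{-4}-(\la-\xi_0+d)^{-4}\big]
\]
is harmonic and nonnegative in the triangle, and is at least $c\kappa^{-4}$ on the slanted sides. By (\ref{int}) and the maximum principle, $\Phi\le CB$ in the triangle. Hence $\Phi(\la_0)\le CB(\la_0)\le C'\kappa_0$.\finprf

\section{Proof of lemma \ref{mono}\label{appB}}

For each of the given $\zeta$, choose two solutions with different orders at $0$. These orders are integer roots of $\nu(\nu-1)=c_{-2}$, so they equal $-l$ and $l+1$ for some integer $l\ge0$. For the solution $s^{-l}\sum_{j\ge0}z_js^j$ with $z_0=1$, we have
\[
j(j-2l-1)\,z_j=c_{-1}z_{j-1}+(c_0-\zeta)z_{j-2}+\sum_{i\ge1}c_i\,z_{j-2-i},
\]
where $z_j=0$ for $j<0$. At $j=2l+1$ the right-hand side must vanish. It is a polynomial in $\zeta$ of degree at most $l$, so it vanishes identically.

Its terms of degree $l$ arise by going from $0$ to $2l+1$ in $l$ steps of length two and one step of length one. Each such term is $c_{-1}(-\zeta)^l$ divided by a product of $l$ numbers $j(j-2l-1)$ with $0<j<2l+1$, all negative. The coefficient of $\zeta^l$ is therefore $c_{-1}$ times a positive number, and $c_{-1}=0$.\finprf

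\end{document}
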